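\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem 3.2}
\newtheorem*{thmB}{Theorem 6.1}
\newtheorem*{thmC}{Theorem 7.1}
\numberwithin{equation}{section}

\newcommand{\Hn}{\mathbb H^n}
\newcommand{\cH}{\overline{\mathbb H}{}^n}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tS}{\widetilde S}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\TOP}{\mathrm{TOP}}

\title[Exotic smoothings and conformal structures]
{Exotic Smoothings of Hyperbolic Manifolds\\ and Flat Conformal Structures}
\author{Claude}
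\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge5$ we construct closed conformally flat manifolds that are
homeomorphic, but neither diffeomorphic nor PL homeomorphic, to closed hyperbolic
manifolds. The number of such smoothings of one hyperbolic manifold can be exponential
in its volume. We also show that every stably parallelizable closed manifold of
dimension at least three, in particular every exotic sphere, becomes conformally flat
after connected sum with a single hyperbolic manifold. Both results follow from a
virtual $h$-principle: a convex cocompact piece of a standard arithmetic hyperbolic
manifold can be exchanged, in a finite cover, for any manifold satisfying the necessary
condition on its tangent bundle, and the result is conformally flat.
\end{abstract}

\maketitle

\section{Introduction}

We compare two kinds of structures on a closed hyperbolic $n$-manifold $M$ that escape
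the Mostow rigidity theorem \cite{Mo}. One kind consists of flat conformal structures.
They can be deformed by bending \cite{JM}, and Apanasov \cite{A1,A2} showed, by building
limit sets from chains of round balls, that the associated varieties of representations
can be disconnected. The other kind consists of smooth structures. For $n\ge5$ a closed
manifold homotopy equivalent to $M$ is homeomorphic to it \cite{FJ1}, but it need not be
diffeomorphic or PL homeomorphic to it, even if it is negatively curved
\cite{FJ2,O,FJO}.

Can an exotic smoothing carry a flat conformal structure? For spheres and tori it cannot.
A closed simply connected conformally flat manifold is the standard sphere by Kuiper's
theorem \cite{Ku}, and a conformally flat homotopy torus is the standard torus by the
classification of structures with nilpotent holonomy \cite{G1}. We show that for
hyperbolic manifolds the answer is the opposite.

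This comes from a general existence theorem. Let $M_0=\Hn/\Gamma$ be a closed
arithmetic manifold defined by a quadratic form, as in Section 2, and let $X^\circ$ be a
compact core of the Kleinian manifold $X$ of a convex cocompact subgroup of infinite
index in $\Gamma$. We call $X$ a $\Gamma$-block. A replacement $Y$ of $X$ is obtained by
substituting for $X^\circ$ any compact connected manifold with the same boundary, and
$M[Y]$ denotes the result of the same substitution in a manifold $M\supset X^\circ$. The
replacement is admissible if the bundle-theoretic obstruction to extending the conformal
structure from $\p X$ over $Y$ vanishes (Section 3).

\begin{thmA}
Let $n\ge3$, and let $Y_1,\dots,Y_r$ be admissible replacements of a $\Gamma$-block $X$.
Then $X^\circ$ embeds isometrically in a finite cover $M$ of $M_0$ in such a way that all
the closed manifolds $M[Y_i]$ are conformally flat.
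\end{thmA}

No handles or further summands are added to $M[Y_i]$. If $Y_i$ is homeomorphic to $X$
relative to the boundary, then $M[Y_i]$ is homeomorphic to the hyperbolic manifold $M$.
This leads to our main application.

\begin{thmB}
Let $n\ge5$. There are a constant $c>0$ and finite covers $M$ of $M_0$, of arbitrarily
large volume, such that $M$ is homeomorphic to at least $\exp(c\vol M)$ closed
conformally flat manifolds, no two of which are PL homeomorphic.
\end{thmB}

Up to the value of $c$, this is the growth rate of the number of all smoothings of
covers of $M_0$. A second application is the case in which $X$ is a ball.

\begin{thmC}
Let $n\ge3$, and let $P_1,\dots,P_r$ be closed connected stably parallelizable
$n$-manifolds. Then $M_0$ has a finite cover $M$ such that all $M\#P_i$ are conformally
flat. Conversely, if $P$ is closed and simply connected and $M\#P$ is conformally flat
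for some closed orientable hyperbolic $M$, then $P$ is stably parallelizable.
\end{thmC}

In particular, for suitable $M$ all the negatively curved exotic manifolds $M\#\Sigma$ of
Farrell and Jones \cite{FJ2} are conformally flat (Corollary 7.2).

The closest earlier result that we know is due to Kapovich \cite{K}: every closed spin
$4$-manifold $P$ is a summand of some closed conformally flat manifold $P\#N$. Hwang
proved an analogue in dimension three (see \cite{K}). There the manifold $N$ is whatever
the construction produces. For our purpose it has to be hyperbolic, and its smooth
structure has to be known exactly. For manifolds without flat conformal structures see
\cite{G1,R}.

Our proof begins with the wrinkling theorem of Eliashberg and Mishachev \cite{EM1}, from
which we obtain a conformal structure that fails only along finitely many nearly flat
discs. The rim of such a disc is an $(n-2)$-knot, and we approximate it by the limit set
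of a hypersurface subgroup of $\Gamma$. The defect is then repaired by a form of
Goldman's grafting \cite{G2}. Finally the repaired places are joined by tunnels made of
round balls, modelled on the ribbons of \cite{A2}, and bending closes the whole
configuration up inside one finite cover of $M_0$.

\section{Conformal structures and arithmetic lattices}

Throughout, $n\ge3$. A \emph{conformal structure} always means a flat one, that is, an
atlas of charts in $S^n$ with M\"obius transition maps. We regard $S^n$ as the
projectivized null cone of $\R^{n+1,1}=\R^{n,1}\oplus\R e$, where $\la e,e\ra=1$. The map
$x\mapsto[x+e]$ identifies the hyperboloid $\Hn\subset\R^{n,1}$ with a round ball in
$S^n$. We use stereographic coordinates $S^n=\R^n\cup\infty$ in which $\Hn$ is the unit
ball, with centre $o$, and a boundary point $\xi$ is the null line through $(1,\xi)$.

Let $\Pi\subset\Hn$ be a hyperplane with unit normal $v$ and boundary sphere $C$. Then
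\begin{equation}\label{lune}
\Pi\times\R/2\pi\Z\longrightarrow S^n\setminus C,\qquad
(x,\varphi)\longmapsto[x+v\cos\varphi+e\sin\varphi]
\end{equation}
is a conformal diffeomorphism taking $\Pi\times[0,\pi]$ onto $\cH\setminus C$. The
translations of $\varphi$ are M\"obius transformations, the \emph{rotations about} $C$.
Such coordinates exist about every round $(n-2)$-sphere in $S^n$.

Fix a totally real number field $k\subset\R$ with ring of integers $\mathcal O$, and an
anisotropic quadratic form $q$ on $k^{n+1}$ with Gram matrix over $\mathcal O$, of
signature $(n,1)$ and definite at the other real places. Identify
$(k^{n+1}\otimes_k\R,q)$ with $\R^{n,1}$. Let $\Gamma$ be a torsion-free subgroup of
finite index in $\mathrm{SO}^+(q,\mathcal O)$, and put $M_0=\Hn/\Gamma$. Every closed
standard arithmetic manifold has a finite cover of this form.

Subspaces, spheres and M\"obius transformations are \emph{rational} if they are defined
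over $k$, and a round ball is rational if its unit normal lies in $k^{n+1}\oplus ke$.
Rational objects of each kind are dense. Rational isometries of $\Hn$ commensurate
$\Gamma$, and the stabilizer in $\Gamma$ of a rational hyperbolic subspace acts
cocompactly on it.

A \emph{$\Gamma$-block} is a compact connected manifold with non-empty boundary and with
an atlas of charts onto open subsets of $\cH$ whose transition maps lie in $\Gamma$. The
hyperbolic metric on its interior is conformally compact, hence complete. So the interior
is $\Hn/G$ for a convex cocompact subgroup $G\subset\Gamma$, and the block is the
Kleinian manifold $(\cH\setminus\Lambda(G))/G$. Conversely, every convex cocompact
subgroup of infinite index gives a block. We need the following theorem of Bergeron,
Haglund and Wise \cite{BHW}, combined with Scott's criterion \cite{Sc}.

\begin{theorem}\label{sep}
Let $G\subset\Gamma$ be convex cocompact and let $L\subset\Hn/G$ be compact. There is a
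subgroup $\Gamma'\supset G$ of finite index in $\Gamma$ that retracts onto $G$ and such
that the covering $\Hn/G\to\Hn/\Gamma'$ is injective on $L$.
\end{theorem}

\section{Formal structures and slits}

A \emph{formal structure} on an $n$-manifold $Y$ consists of a flat $S^n$-bundle
$E\to Y$ with M\"obius holonomy, a section $s$, and an isomorphism $TY\to s^*V$, where
$V$ is the vertical tangent bundle of $E$. A conformal structure determines a formal one,
in which $s$ is the developing section and the isomorphism is its derivative.

Let $X$ be a $\Gamma$-block and $X^\circ$ the complement of an open collar of $\p X$. A
\emph{replacement} of $X$ is a smooth manifold $Y=(X\setminus\Int X^\circ)\cup Y^\circ$,
where $Y^\circ$ is compact and connected and $\p Y^\circ=\p X^\circ$. It is
\emph{admissible} if the formal structure of the collar extends over $Y$. For any
$n$-manifold $N$ containing $X^\circ$ we write
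\[
N[Y]=(N\setminus\Int X^\circ)\cup Y^\circ .
\]

\begin{lemma}\label{crit}
Suppose that a map $h\colon Y\to X$ is the identity on the collar, and that $TY$ and
$h^*TX$ are stably isomorphic relative to the collar. Then $Y$ is admissible.
\end{lemma}

\begin{proof}
The M\"obius group deformation retracts to $\mathrm O(n+1)$. Hence the flat bundle of $X$
is the sphere bundle of a vector bundle $\zeta$, and the developing section identifies
$\zeta$ with $TX\oplus\R$. Since $\mathrm O/\mathrm O(n+1)$ is $n$-connected, there is an
isomorphism $TY\oplus\R\cong h^*\zeta$ that is standard on the collar. The image of the
summand $\R$ defines a section $s$ of the induced flat sphere bundle, and
$TY\cong h^*\zeta/\R s\cong s^*V$.
\end{proof}

\begin{theorem}\label{main}
Let $Y_1,\dots,Y_r$ be admissible replacements of a $\Gamma$-block $X$. Then $X^\circ$
embeds isometrically in a finite cover $M$ of $M_0$ in such a way that all the closed
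manifolds $M[Y_i]$ are conformally flat.
\end{theorem}

The proof is completed in Section 5. Its first step makes the formal structure genuine
outside defects of a very simple kind. Let $D_\rho$ be the closed disc of radius $\rho$
in $\R^{n-1}$. A \emph{conformal structure with $\ep$-slits} on $Y$ consists of finitely
many disjoint smoothly embedded boxes $D_2\times[-\tau,\tau]\subset\Int Y$ and a
conformal structure on the complement of their central discs $D_{1/2}\times0$. On the
halves $\pm t>0$ of each box this structure must be given by charts
\begin{equation}\label{slit}
(x,t)\longmapsto\bigl(x,\ f_\pm(x)+t\bigr)\in\R^n,
\end{equation}
where $f_\pm$ are smooth functions on $D_2$, depending on the box, with
$\|f_\pm\|_{C^2}<\ep$ and $f_+=f_-$ for $|x|\ge1/2$. The thickness $\tau$ may be
arbitrarily small.

\begin{lemma}\label{slits}
For every $\ep>0$, an admissible replacement $Y$ has a conformal structure with
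$\ep$-slits that agrees with the structure of $X$ near the boundary.
\end{lemma}

\begin{proof}
A map $Y\to E$ transverse to the flat foliation induces a conformal structure.
Transversality is an open condition invariant under diffeomorphisms of $Y$, and the
formal structure is a formal solution of it. By Gromov's $h$-principle near polyhedra of
positive codimension \cite[\S7.2]{EM2}, we may deform this solution, relative to a
neighbourhood of $\p Y$, until it is genuine near the $(n-1)$-skeleton of a
triangulation.

Over an $n$-simplex $\sigma$ the flat bundle is trivial. So we have a bundle map
$T\sigma\to TS^n$, bijective on fibres, which near $\p\sigma$ is the derivative of a
local diffeomorphism. In this situation the wrinkling theorem \cite{EM1} provides a map
$\sigma\to S^n$ with the same germ along $\p\sigma$ that is a local diffeomorphism
outside finitely many disjoint balls. Near each ball it is equivalent, by smooth changes
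of coordinates, to the map
\[
(y,z)\longmapsto\bigl(y,\,p(y,z)\bigr),\qquad p(y,z)=z^3+3(|y|^2-1)z,
\]
on a neighbourhood of the closed unit ball of $\R^{n-1}\times\R$.

We treat one wrinkle. Its image lies in an open set $U\subset\R^{n-1}\times\R$ carrying a
conformal structure induced from $S^n$. In its domain choose a region
\[
Q=\{(y,z):\ y\in D_{1+\delta},\ |z|\le a(y)\},
\]
with $a$ smooth and positive, whose interior contains the closed unit ball. Put
$h_0=p(\cdot,-a)$, $h_1=p(\cdot,a)$ and $h_s=(1-s)h_0+sh_1$. The graphs of the $h_s$,
$0\le s\le1$, lie in the image of $Q$, hence in $U$. We have $\p p/\p z>0$ near $\p Q$,
and $h_1>h_0$ for $|y|>1$. Write $h_1-h_0=c+g$, where the function $c$ is smooth and
positive and $g$ has compact support in $\Int D_{1+\delta}$.

By compactness there is a scale $\rho>0$ with the following property. Take a point of the
graph of some $h_s$ over the support of $g$. After a conformal chart from a fixed finite
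atlas, a Euclidean motion and magnification by $1/\rho$, this point is the origin and the
graph is locally the graph of a function on $D_2$ of $C^2$-norm less than $\ep/2$. Write
$g=g_1+\dots+g_A$ by a partition of unity with supports of diameter much smaller than
$\rho$.

For a large integer $N$, pass from $h_0$ to $h_1$ by repeating the following cycle $N$
times. For $i=1,\dots,A$ in turn, add to the current function first $c/(2NA)$, then
$g_i/N$, then $c/(2NA)$ again. All the functions obtained are within $O(1/N)$ of the
family $h_s$ in $C^2$. Each addition of $c/(2NA)$ sweeps out a slab in $U$ between two
graphs. Glue the top of each slab to the bottom of the next by projection along the
$z$-axis. The resulting stack is an interval bundle over $D_{1+\delta}$ with the same
boundary germ as $Q$, so it is diffeomorphic to $Q$ relative to this germ. We substitute
it for $Q$.

Each slab has the conformal structure of $U$, and these structures fit together except at
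an interface where $g_i/N$ was added, over the support of $g_i$. For large $N$, in the
magnified chart the two faces of this interface are graphs of functions $f_\pm$ as
required in \eqref{slit}. Their gluing map is a diffeomorphism of $D_2$ supported in
$D_{1/2}$ and $C^1$-close to the identity. We replace it by the identity, to which it is
isotopic. Thin neighbourhoods of these parts of the interfaces are the required boxes.
\end{proof}

\section{Limit spheres near a given knot}

Let $f$ be a smooth function on $D_2$ with $\|f\|_{C^2}<\ep$. Its graph meets $\p\Hn$ in
an unknotted $(n-2)$-sphere $Z$ close to the equator, which in general is not round. We
need limit sets in arbitrarily thin tubes about $Z$, with $\ep$ independent of the tube.

\begin{proposition}\label{limit}
There is $\ep=\ep(\Gamma)>0$ with the following property. Let $Z$ be as above and let $T$
be any sufficiently thin closed tubular neighbourhood of $Z$ in $S^n$. Then there are a
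closed $(n-1)$-manifold $S$ with fundamental group $\Delta\subset\Gamma$ and universal
cover $\tS$, and a $\Delta$-equivariant open smooth embedding
\[
\Phi\colon\tS\times\R/2\pi\Z\longrightarrow S^n,
\]
such that
\begin{enumerate}
\item $\Phi^{-1}(\cH)=\tS\times[0,\pi]$;
\item the image of $\Phi$ contains $S^n\setminus\Int T$, and this inclusion induces an
isomorphism of fundamental groups.
\end{enumerate}
\end{proposition}

We obtain $S$ by cutting and pasting totally geodesic hypersurfaces. The use of
congruence subgroups to control their intersections goes back to \cite{Mi,CD}, and the
map $\Phi$ is a variant of the hyperbolic Gauss map \cite{E}. Nearly geodesic
hypersurfaces are studied from another point of view in \cite{HJ}.

\begin{proof}
All constants in $O(\cdot)$ below depend only on $\Gamma$. Near a point $y\in\Hn$,
vectors of $\R^{n,1}=\R y\oplus y^\perp$ are measured in the Euclidean norm obtained by
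changing the sign of the form on $\R y$.

\emph{Step 1: rational spheres.} The projection $Z'\subset\R^{n-1}$ of $Z$ is $C^2$-close
to the unit sphere, hence uniformly convex. Let $\eta_b$ be its outer unit normal at
$b\in Z'$. For a suitable constant $C_0$ the affine function
\[
\ell_b(x)=f(b)+df_b(x-b)+C_0\ep\,\eta_b\cdot(x-b)
\]
satisfies $\ell_b\le f$ on $Z'$, with equality at $b$, and its coefficients are $O(\ep)$.
Its graph cuts $\p\Hn$ in a round sphere that touches $Z$ from below. These spheres and
$Z$ are graphs over the equator along the meridians. By compactness, finitely many of the
spheres have their upper envelope in $\Int T$, and this persists when we perturb them to
rational spheres. So there are unit normals $v_1,\dots,v_l$ of rational hyperplanes, all
within $O(\ep)$ of the upward unit normal of the equatorial hyperplane, such that
\begin{equation}\label{env}
Z^*=\bigl\{\xi\in\p\Hn:\ \min_j\la(1,\xi),v_j\ra=0\bigr\}\subset\Int T .
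\end{equation}

\emph{Step 2: a congruence subgroup.} Fix a large number $R$, to be specified in Step 6
in terms of $T$ and the $v_j$. Let $\Gamma_m\subset\Gamma$ be the kernel of reduction
modulo a large integer $m$, and let $\mathcal V$ be the disjoint union of the orbits
$\Gamma_mv_j$. Choose multiples $\hat v_j\in\mathcal O^{n+1}$ of the $v_j$.

If the hyperplanes of $\gamma v_i$ and $\gamma'v_j$ meet a common ball of radius $10$,
then all conjugates of the algebraic integer $\la\gamma\hat v_i,\gamma'\hat v_j\ra$ are
bounded independently of $m$, since $q$ is definite at the other places. This integer
therefore belongs to a fixed finite set. For $\gamma,\gamma'\in\Gamma_m$ it is congruent
to $\la\hat v_i,\hat v_j\ra$, and so equal to it when $m$ is large. Thus
\begin{equation}\label{par}
\la v,v'\ra=1+O(\ep)
\end{equation}
whenever the hyperplanes of $v,v'\in\mathcal V$ meet a common ball of radius $10$. The
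same argument, applied to the coordinates of $\gamma\hat v_j$, shows that for large $m$
the only members of $\mathcal V$ whose hyperplanes meet $B(o,R+1)$ are $v_1,\dots,v_l$.

\emph{Step 3: the hypersurface.} Let $\psi$ be a smooth function equal to $0$ on
$(-\infty,-1]$ and to $1$ on $[1,\infty)$, with $\psi'>0$ in between. Define a
$\Gamma_m$-invariant smooth map
\[
F\colon\Hn\to\R/\Z,\qquad F(y)=\sum_{v\in\mathcal V}\psi\bigl(\la y,v\ra/\ep\bigr)\bmod1 .
\]
Locally only finitely many terms are not integers. At a point $y$ with $F(y)=1/2$, the
differential $dF$ is a positive multiple of $\la\cdot,w_0(y)\ra$, where $w_0(y)$ is a
convex combination of vectors $v\in\mathcal V$ with $|\la y,v\ra|<\ep$. By \eqref{par},
$\la w_0,w_0\ra=1+O(\ep)$. Hence $1/2$ is a regular value, and the unit normal of its
level set is $\nu(y)=w_0(y)+O(\ep)$. Using \eqref{par} again,
\begin{equation}\label{nu}
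\la\nu(y),\nu(y')\ra=1+O(\ep)\qquad\text{if }d(y,y')\le3 .
\end{equation}
Because only convex combinations occur, these estimates do not depend on $l$.

On $B(o,R)$ the map $F$ lifts to the real function
$F_0=\sum_{j=1}^l\psi(\la\cdot,v_j\ra/\ep)$. There is a point $y_0$ on the vertical axis,
within $O(\ep)$ of $o$, with $F_0(y_0)=l-1/2$. Let $\tS$ be the component of
$F^{-1}(1/2)$ through $y_0$, and let $\Delta$ be its stabilizer in $\Gamma_m$. Then
$S=\tS/\Delta$ is a closed manifold. If $y$ is joined to $y_0$ by a path in
$\tS\cap B(o,R)$, then $F_0(y)=l-1/2$, which forces
\begin{equation}\label{top}
\bigl|\min_j\la y,v_j\ra\bigr|<\ep .
\end{equation}

\emph{Step 4: a slowly varying transversal.} Let $y(t)$, $0\le t\le3$, be a path of unit
speed in $\tS$, and put $s(t)=\la y(t),\nu(y(0))\ra$. The vector $u=\nu(y(0))+s\,y(t)$ is
tangent to $\Hn$ at $y(t)$, and $|u|^2=1+s^2$. By \eqref{nu},
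\[
|u-\nu(y(t))|^2=s^2+O(\ep),\qquad
|s'|=|\la y',u-\nu(y(t))\ra|\le|s|+O(\sqrt\ep).
\]
Since $s(0)=0$, both $s$ and $\nu(y(t))-\nu(y(0))$ are $O(\sqrt\ep)$. So, about any of
its points $y$, the hypersurface $\tS$ contains a graph of small height and slope over
the disc of radius $2$ in its tangent hyperplane. This graph contains the component of
$\tS\cap B(y,1)$ through $y$, and $\nu$ varies by $O(\sqrt\ep)$ on it.

Lift to $\Hn$ a fixed finite partition of unity on $M_0$, subordinate to embedded balls
of radius less than $1/4$. On each component of the intersection of $\tS$ with one of the
lifted balls, choose one value of $\nu$, equivariantly under $\Delta$. Average these
constant vectors by the partition of unity. The result is a $\Delta$-equivariant smooth
map $w_1\colon\tS\to\R^{n,1}$ with $w_1=\nu+O(\sqrt\ep)$ and $dw_1=O(\sqrt\ep)$. Project
$w_1(y)$ to $y^\perp$ and normalize. As $\la w_1,y\ra$ and its derivative are
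$O(\sqrt\ep)$, we obtain an equivariant unit vector field $w$ along $\tS$ with
\begin{equation}\label{slow}
|\la a,w\ra|+|dw(a)|=O(\sqrt\ep)\,|a|\qquad\text{for all }a\in T\tS .
\end{equation}

\emph{Step 5: the embedding.} Define
\[
\Psi(y,t)=y\cosh t+w(y)\sinh t,\qquad
\Phi(y,\varphi)=[\,y+w(y)\cos\varphi+e\sin\varphi\,].
\]
Let $\perp$ denote the component orthogonal to $y$ and $w$. Differentiating the two
vectors above gives the quadratic forms
\begin{gather*}
|a^\perp\cosh t+dw(a)^\perp\sinh t|^2+\bigl(dt+\la a,w\ra\bigr)^2,\\
|a^\perp+dw(a)^\perp\cos\varphi|^2+\bigl(d\varphi-\la a,w\ra\sin\varphi\bigr)^2 .
\end{gather*}
By \eqref{slow}, for small $\ep$ each is at least one quarter of the product metric. Thus
$\Psi$ pulls the hyperbolic metric back to a complete metric. It is therefore a covering,
hence a diffeomorphism $\tS\times\R\to\Hn$. In particular $\tS$ is simply connected.

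Likewise $\Phi$ is a local diffeomorphism. For $0<\varphi<\pi$ it equals $\Psi$ with
$\sinh t=\cot\varphi$. So it maps $\tS\times(0,\pi)$ and $\tS\times(\pi,2\pi)$
bijectively onto the two open balls bounded by $\p\Hn$, and it maps $\tS\times\{0,\pi\}$
into $\p\Hn$. An open map that is injective over a dense set is injective. Hence $\Phi$
is an embedding, and (1) holds.

\emph{Step 6: the limit set.} Let $\xi\in\p\Hn$ lie outside the image of $\Phi$, and let
$\Psi(y_i,t_i)\to\xi$. Then $y_i$ leaves every compact subset of $\tS$. Join $y_0$ to
$y_i$ by a shortest path in $\tS$ and continue along $\Psi(y_i,\cdot)$ to
$\Psi(y_i,t_i)$. By the estimate of Step 5 these paths are quasi-geodesics with universal
constants. By the Morse lemma, the ray from $y_0$ to $\xi$ passes within a universal
distance of a point $y\in\tS$ at intrinsic distance $R/2$ from $y_0$. This point
satisfies $d(y_0,y)\ge R/4$ and \eqref{top}. So in the closed unit ball its distances to
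both $\xi$ and $Z^*$ tend to zero as $R\to\infty$, uniformly in $\xi$ and $m$. By
\eqref{env} we can choose $R$ so that every such $\xi$ lies in $\Int T$.

Finally, the circle $\Phi(y_0,\cdot)$ generates the fundamental group of the image of
$\Phi$. It is $O(\sqrt\ep)$-close to the vertical axis of $\R^n\cup\infty$, so it also
generates $\pi_1(S^n\setminus\Int T)\cong\Z$. This proves (2).
\end{proof}

\section{Basic construction}

Fix a $\Gamma$-block $X$, an admissible replacement $Y$, and a compact set
$L\subset\Int X$ containing $X^\circ$. We first remove the slits at the price of adding
blocks.

\begin{lemma}\label{fill}
There are $\Gamma$-blocks $X_1,\dots,X_N$ and a conformal structure on
\[
W_1=Y\#X_1\#\cdots\#X_N
\]
that agrees near the boundary with the structure of $X\sqcup X_1\sqcup\dots\sqcup X_N$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{slits} with $\ep=\ep(\Gamma)$ and consider one box, with its charts
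\eqref{slit}. The graphs of $f_\pm$ meet $\p\Hn$ in the same sphere $Z$. Choose a tube
$T$ about $Z$ so thin that it lies in the image of the part $1/2<|x|<2$ of the open box,
and such that the common graph meets its normal discs in diameters. Then
$K_0=S^n\setminus\Int T$ is diffeomorphic to $D^{n-1}\times S^1$. The parts $\Sigma_\pm$
of the two graphs that lie in $\Hn\cap K_0$ are meridian discs of $K_0$, and they
coincide near their boundary. Let $Y'$ be obtained from $Y$ by removing $\Int T$ and
cutting along the disc of $\{t=0\}$ that it surrounds. Near its new boundary, $Y'$ is
developed above $\Sigma_+$, outside $T$, and below $\Sigma_-$.

Take $S$ and $\Phi$ from Proposition \ref{limit}, and use $\Phi$ to give $S\times\R$ a
conformal structure. By (2), the preimage of $K_0$ in $\tS\times\R$ is the universal
cover of $K_0$. In it, let $K$ be the region that starts on the upper side of a lift of
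$\Sigma_+$, goes once around $T$, and ends on the lower side of a lift of $\Sigma_-$.
This is a ball with corners. A neighbourhood of $\p K$ in $K$ is developed in exactly the
same way as a neighbourhood of the new boundary in $Y'$.

Since $\Delta$ is residually finite, after replacing $S$ by a finite cover we may assume
that any given compact set, and in particular $K$, embeds in $S\times\R$. For large $j$
the ball $K$ lies in the interior of
\[
\widehat X=S\times[-2\pi j,\ 2\pi j+\pi].
\]
By (1), $S\times[0,\pi]$ is a $\Gamma$-block, and there is a diffeomorphism from it to
$\widehat X$ that is conformal near the boundary. The conformal structures of $Y'$ and
$\widehat X\setminus\Int K$ fit together along $\p K$, and their union no longer has this
slit.

We claim that the union is the ordinary connected sum $Y\#\widehat X$, with no homotopy
sphere added. Suppose first that $f_+=f_-$. Then the box is embedded in $S^n$, and
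$T\cup\Sigma_+$ has a regular neighbourhood in it which is a standard ball of $S^n$. The
complementary ball lies in $K$, and our gluing is the connected sum along these two
balls. In general, deform $f_+$ linearly to $f_-$. This gives a smooth family of gluings,
so the diffeomorphism type relative to the boundary does not change. Treating all boxes
in this way proves the lemma.
\end{proof}

This construction leaves two freedoms. We may move $K$ in $\widehat X$ by any M\"obius
transformation close to the identity before gluing. We may also replace $S$ by a further
finite cover, lifting $K$ together with any simply connected set containing it.

Next we turn the connected sums into boundary connected sums by drilling tunnels.

\begin{lemma}\label{tunnel}
There are a $\Gamma$-block $X'$ whose interior contains $L$ isometrically, a compact
manifold with corners $W_2$ carrying a conformal structure, and a homeomorphism
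$h\colon W_2\to X'[Y]$, with the following properties.
\begin{enumerate}
\item The corners of $W_2$ form finitely many disjoint round $(n-2)$-spheres, called
creases. Away from them $h$ is a diffeomorphism, conformal near the boundary.
\item Each crease is mapped to a rational sphere in a chart of $X'$. Near it, in the
coordinates \eqref{lune}, $W_2$ is given by $0\le\varphi\le\alpha$ and
$h(x,\varphi)=(x,\theta(\varphi))$, where $\theta\colon[0,\alpha]\to[0,\pi]$ is a
diffeomorphism with derivative $1$ near both ends.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The tunnels.} In $W_1$ choose disjoint embedded arcs from $\p Y$ to each $\p X_i$,
orthogonal to the boundary. The $i$-th arc should cross the $i$-th connecting sphere once
and miss the others. We describe the construction for one arc and carry it out for all of
them.

Continue a chart of the block $X$ analytically along the arc. At the far end it equals
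$\mu\circ\chi$, where $\chi$ is a chart of the block $X_i$ and $\mu$ is a M\"obius
transformation. By moving $K$ slightly we make $\mu$ rational. In the developed
coordinates choose a chain of rational open balls
\[
O_0=S^n\setminus\cH,\quad O_1,\ \dots,\ O_{m-1},\quad O_m=\mu(O_0).
\]
Here $O_1,\dots,O_{m-1}$ are small beads covering the arc. We require that the boundaries
of consecutive balls cross transversally, that in $W_1$ non-consecutive beads have
disjoint closures, and that only the first and last beads meet $\p W_1$. For instance, in
a metric of the conformal class take beads of radius about $\rho$, with centres spaced
$3\rho/2$ apart and the extreme centres $\rho/2$ from the ends of the arc. For small
$\rho$ the requirements hold, and they are open conditions. Let $W_2$ be $W_1$ with the
beads removed. Its creases are $C_j=\p O_{j-1}\cap\p O_j$, $1\le j\le m$.

\emph{The model.} Let $r_j$ be the rotation about $C_j$ taking $O_j$ to $O_{j-1}$. It is
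rational: if $e_j$ denotes the outward unit normal of $O_j$, it is the product of the
reflections in $e_j+e_{j-1}$ and in $e_{j-1}$. Put $u_j=r_1\cdots r_j$. Then
$u_j(O_j)=O_0$, so $g=u_m\mu$ is a rational isometry of $\Hn$. Passing to a finite cover
of $X_i$, we may assume that $g\Delta g^{-1}\subset\Gamma$, where $\Delta$ is the
holonomy group of $X_i$ in the chart $\chi$.

In this chart choose a small round disc $\beta\subset\p X_i$ whose interior contains the
trace of the closed last bead, and put $\beta^*=\p\Hn\setminus\Int\beta$. The rotations
successively carry $\mu(\beta^*)$ into $O_{j}\cap\p O_{j-1}$, for $j=m,\dots,1$. Thus
$g(\beta^*)$ is a round disc in $O_1\cap\p X$. Remove from $X_i$ the hyperbolic
half-space over $\beta$, remove from $X$ the half-space over $g(\beta^*)$, and glue the
two bounding hyperplanes by $g$. Doing this for every $i$ gives a $\Gamma$-block
\[
X'\cong X\natural X_1\natural\cdots\natural X_N ,
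\]
which contains $L$ if the beads are small.

\emph{The homeomorphism.} Relative to its boundary, $X_i$ is diffeomorphic to
$\cH\natural X_i$, where $\beta^*$ is attached to $\beta$ by the reflection in $\p\beta$.
The ball $K$, together with the part of the tunnel in this summand of $W_1$, can be
pushed into the half-space over $\beta$ by an isotopy fixing the boundary. So we may
assume that they lie in the summand $\cH$. Therefore
\[
W_1=W_0\natural X_1\natural\cdots\natural X_N,\qquad W_0=Y\#\cH\#\cdots\#\cH ,
\]
and all tunnels lie in $W_0$. Fill each new boundary sphere of $W_0$ with its ball $O_m$.
The result is $Y\#S^n\#\cdots\#S^n=Y$. In this way $W_0$ minus the beads is identified
with $Y$ minus the balls $O_1,\dots,O_m$ of all the chains, and a conformal structure is
defined near $\p Y$ and near these closed balls.

We now restore the balls one at a time. In coordinates \eqref{lune} about $C_j$,
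\[
O_{j-1}=\{\pi<\varphi<2\pi\},\qquad O_j=\{\alpha_j<\varphi<\alpha_j+\pi\},
\qquad 0<\alpha_j<\pi .
\]
Choose a diffeomorphism $\theta_j\colon[0,\alpha_j]\to[0,\pi]$ that is the identity on
$[0,\alpha_j-\delta]$ and a translation near $\alpha_j$. For small $\delta$ the lune
$\{\alpha_j-\delta\le\varphi\le\pi\}$ lies in a small neighbourhood of
$\overline{O_j}\setminus O_{j-1}$. So $(x,\varphi)\mapsto(x,\theta_j(\varphi))$ extends by
the identity to a homeomorphism
\[
h_j\colon Y\setminus(O_1\cup\dots\cup O_j)\longrightarrow
Y\setminus(O_1\cup\dots\cup O_{j-1}).
\]
It is a diffeomorphism off $C_j$. It equals $r_j$ near the open face
$\{\varphi=\alpha_j\}$ and the identity near the other open faces.

The composite $h_1\cdots h_m$ therefore equals $u_j$ near the open face on $\p O_j$. It
maps $C_j$ to the rational sphere $u_j(C_j)$ in the initial chart of $X$, and has the
form (2) there. It carries the attaching disc $\mu(\beta^*)$ of $X_i$ to $g(\beta^*)$ by
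$u_m$, which is the attachment used to define $X'$. Hence it extends by the identity over
the $X_i$ to a homeomorphism $h\colon W_2\to X'[Y]$, a diffeomorphism off the creases,
whose restriction to each face is M\"obius. By uniqueness of collars we may take $h$
conformal near the boundary also along the spheres $\p\beta$.
\end{proof}

It remains to remove the creases. This is done by bending along closed totally geodesic
hypersurfaces.

\begin{proposition}\label{open}
There are a $\Gamma$-block $X^+$ whose interior contains $L$ isometrically, and a
conformal structure on $X^+[Y]$ that agrees with the structure of $X^+$ near the boundary.
\end{proposition}

\begin{proof}
Let $C=\p\Pi$ be the image of a crease, and let $B\subset\Pi$ be a large closed ball. The
crease and its image have neighbourhoods
\[
C\cup\bigl((\Pi\setminus B)\times[0,\alpha]\bigr)\subset W_2,\qquad
C\cup\bigl((\Pi\setminus B)\times[0,\pi]\bigr)\subset X',
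\]
which correspond under $h$. For large $B$ those of different creases are disjoint and
miss $L$. Since $\Pi$ is rational and $\Gamma$ is residually finite, there is a subgroup
$A\subset\Gamma$ preserving $\Pi$ and its sides such that $H=\Pi/A$ is closed and $B$
embeds in $H$. Replace the two neighbourhoods by
\[
(H\setminus B)\times[0,\alpha]\qquad\text{and}\qquad(H\setminus B)\times[0,\pi],
\]
with the conformal structures given by \eqref{lune}.

When this has been done at every crease, $W_2$ has become a compact manifold $W_3$ with a
conformal structure and without corners. The block $X'$ has become a compact manifold
$X^+$ with charts in $\cH$ and transition maps in $\Gamma$, that is, a $\Gamma$-block. The
formula $(x,\varphi)\mapsto(x,\theta(\varphi))$ extends $h$ over the new pieces. This
gives a diffeomorphism $W_3\to X^+[Y]$, which is conformal near the whole boundary
because $\theta$ is a translation near both ends.
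\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{open} to $Y_1$. The structure on $X^+[Y_1]$ differs from that of
$X^+$ only within a compact set $L_1\subset\Int X^+$. Now $X^+[Y_2]$ is an admissible
replacement of $X^+$, and we apply the proposition to it with $L\supset L_1$. Continuing,
we obtain a block with interior $\Hn/G$, and a compact set $L_r\supset X^\circ$ in it,
such that every $(\Hn/G)[Y_i]$ has a conformal structure equal to the hyperbolic one
outside $L_r$. By Theorem \ref{sep}, a neighbourhood of $L_r$ embeds isometrically in a
finite cover $M$ of $M_0$. Each of the structures extends over $M[Y_i]$ by the hyperbolic
structure of $M$.
\end{proof}

\section{Exotic smoothings of hyperbolic manifolds}

We recall the smoothing theory of Kirby and Siebenmann \cite[Essay IV]{KS}. For a compact
smooth manifold $X$ of dimension at least $5$, the concordance classes of smooth
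structures that are standard near $\p X$ correspond bijectively to
$[X/\p X,\TOP/\mathrm O]$. Composition with $\TOP/\mathrm O\to B\mathrm O$ gives the
stable difference of the tangent bundles relative to the boundary. Composition with
$\TOP/\mathrm O\to\TOP/\mathrm{PL}=K(\Z_2,3)$ gives a class
$\kappa\in H^3(X,\p X;\Z_2)$, which classifies the underlying PL structure up to
concordance. This last map is an isomorphism on $\pi_3$.

\begin{theorem}\label{exotic}
Let $n\ge5$. There are a constant $c>0$ and finite covers $M$ of $M_0$, of arbitrarily
large volume, such that $M$ is homeomorphic to at least $\exp(c\vol M)$ closed
conformally flat manifolds, no two of which are PL homeomorphic.
\end{theorem}

\begin{proof}
Choose a rational subspace $\mathbb H^{n-3}\subset\Hn$. Its stabilizer in $\Gamma$ acts on
the totally definite orthogonal complement through a finite group. Let $\Delta$ be the
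kernel of this action. The block of $\Delta$ is $X=Z\times D^3$, where
$Z=\mathbb H^{n-3}/\Delta$ is closed. By Theorem \ref{sep} we may assume, after passing to
a subgroup of finite index, that $\Gamma$ retracts onto $\Delta$.

Let $Y$ be the smoothing of $X$ classified by
\[
X/\p X\longrightarrow D^3/\p D^3=S^3\longrightarrow\TOP/\mathrm O ,
\]
where the second map generates $\pi_3(\TOP/\mathrm O)=\Z_2$. Its class $\kappa$ is
Poincar\'e dual to $Z$. Since $\pi_3(B\mathrm O)=0$, Lemma \ref{crit} shows that $Y$ is an
admissible replacement of $X$. Proposition \ref{open} gives a block $X^+$, with group
$G\supset\Delta$, and a conformal structure on $X^+[Y]$ that is standard outside a compact
connected set $L\subset\Int X^+$ containing $X^\circ$.

The pairs of fixed points of elements of $\Gamma$ are dense. So in a boundary chart of
$X^+$, away from $L$, there are two small disjoint half-spaces such that an element of
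$\Gamma$ carries the complement of one onto the other. Removing them and gluing their
hyperplanes gives a block that contains $L$ and has group $G*\Z$. By Theorem \ref{sep}, a
neighbourhood of $L$ embeds in a finite cover $M_1$ of $M_0$ whose group retracts onto
$G*\Z$, and hence onto $\Delta*\Z$. The retraction is induced by a map $M_1\to Z\vee S^1$.

Let $M_d$ be the cover of $M_1$ induced from the $d$-fold cover of $S^1$. It contains $d$
disjoint lifts of $L$, and in them lifts $Z_1,\dots,Z_d$ of $Z$. These map by homotopy
equivalences to the $d$ different copies of $Z$ in the corresponding cover of
$Z\vee S^1$. So their classes in $H_{n-3}(M_d;\Z_2)$ are independent. For
$I\subset\{1,\dots,d\}$, make the replacement and change the conformal structure in the
lifts of $L$ indexed by $I$. We get a conformally flat smoothing $N_I$ of $M_d$ whose
class $\kappa_I$ is dual to $\sum_{i\in I}[Z_i]$. The $2^d$ classes $\kappa_I$ are
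distinct.

Suppose that $f\colon N_I\to N_J$ is a PL homeomorphism. As a self-homeomorphism of $M_d$
it is homotopic to an isometry $a$, by Mostow rigidity. By the theorem of Farrell and
Jones \cite{FJ1}, a homotopy equivalence of $M_d\times[0,1]$ that is a homeomorphism on
the boundary is homotopic, relative to the boundary, to a homeomorphism. Thus $f$ and $a$
are pseudo-isotopic, and they pull the PL structure of $N_J$ back to concordant
structures. It follows that $\kappa_I=a^*\kappa_J$.

The volumes of hyperbolic $n$-orbifolds have a positive lower bound, so the isometry group
of $M_d$ has order at most $C d$ for a constant $C$. Hence the $N_I$ represent at least
$2^d/(Cd)$ PL types, while $\vol M_d=d\vol M_1$.
\end{proof}

A cover of $M_0$ has a triangulation with $O(\vol)$ simplices, and the homotopy groups of
$\TOP/\mathrm O$ are finite. So the number of all its smoothings is at most exponential in
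the volume, and the order of growth in Theorem \ref{exotic} cannot be improved.

\section{Connected sums with hyperbolic manifolds}

We finish with the case of the trivial subgroup of $\Gamma$. It shows exactly how much of
Kuiper's theorem survives the addition of one hyperbolic summand.

\begin{theorem}\label{sums}
Let $P_1,\dots,P_r$ be closed connected stably parallelizable $n$-manifolds. Then $M_0$
has a finite cover $M$ such that all $M\#P_i$ are conformally flat. Conversely, if $P$ is
closed and simply connected and $M\#P$ is conformally flat for some closed orientable
hyperbolic $M$, then $P$ is stably parallelizable.
\end{theorem}

\begin{proof}
Take $X=\cH$, and let $Y_i$ be $P_i$ minus an open ball. A stable framing of $P_i$ may be
assumed standard near that ball, so $Y_i$ is admissible by Lemma \ref{crit}. As
$M[Y_i]=M\#P_i$, the first statement follows from Theorem \ref{main}.

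For the converse, the developing map immerses the simply connected manifold
$P\setminus\text{ball}$ in $S^n$. So $TP$ is stably trivial away from a point. The
Pontryagin forms of a conformally flat metric vanish. Hence the Pontryagin numbers of $M$
and of $M\#P$ are zero, and so are those of $P$. The remaining obstruction to a stable
framing lies in the kernel of the $J$-homomorphism on $\pi_{n-1}(\mathrm{SO})$. This
kernel is zero unless $4$ divides $n$, and in that case the obstruction is detected by the
top Pontryagin class \cite[proof of Theorem 3.1]{KM}. So it vanishes.
\end{proof}

The first statement applies to all closed orientable $3$-manifolds, all closed spin
$4$-manifolds of signature zero, all products of spheres, and all homotopy spheres
\cite{KM}.

\begin{corollary}
Let $n\ge5$ and $\delta>0$. There is a finite cover $M$ of $M_0$ such that, for every
homotopy $n$-sphere $\Sigma$, the manifold $M\#\Sigma$ carries a conformally flat metric,
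and also a metric with sectional curvatures in $[-1-\delta,-1+\delta]$. These manifolds
are all homeomorphic to $M$, and two of them are diffeomorphic only if the homotopy
spheres are.
\end{corollary}

\begin{proof}
By Sullivan's theorem \cite{Su} and residual finiteness, we may assume that $M_0$ is
stably parallelizable and has injectivity radius as large as we wish. All its covers
inherit both properties, and for such manifolds the assertions on curvature and on
diffeomorphism types are proved in \cite{FJ2}. There are finitely many oriented homotopy
$n$-spheres \cite{KM}, so Theorem \ref{sums} provides one cover for all of them.
\end{proof}

Two limitations of the method should be noted. The cover $M$ in Theorem \ref{main} depends
on the replacements. Also, the grafting in Lemma \ref{fill} makes the developing map
non-injective. We do not know whether an exotic smoothing of a closed hyperbolic manifold
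can be the quotient of a domain in $S^n$ by a Kleinian group.

\begin{thebibliography}{BHW}

\bibitem[A1]{A1} B. Apanasov, \emph{Non-standard uniformized conformal structures on
hyperbolic manifolds}, Invent. Math. \textbf{105} (1991), 137--152.

\bibitem[A2]{A2} B. Apanasov, \emph{Two-dimensional knots and representations of
hyperbolic groups}, arXiv preprint, February 2001.

\bibitem[BHW]{BHW} N. Bergeron, F. Haglund and D. Wise, \emph{Hyperplane sections in
arithmetic hyperbolic manifolds}, J. London Math. Soc. \textbf{83} (2011), 431--448.

\bibitem[CD]{CD} R. Charney and M. Davis, \emph{Strict hyperbolization}, Topology
\textbf{34} (1995), 329--350.

\bibitem[EM1]{EM1} Y. Eliashberg and N. Mishachev, \emph{Wrinkling of smooth mappings and
its applications. I}, Invent. Math. \textbf{130} (1997), 345--369.

\bibitem[EM2]{EM2} Y. Eliashberg and N. Mishachev, \emph{Introduction to the
$h$-principle}, Graduate Studies in Math. \textbf{48}, Amer. Math. Soc., 2002.

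\bibitem[E]{E} C. Epstein, \emph{The hyperbolic Gauss map and quasiconformal
reflections}, J. Reine Angew. Math. \textbf{372} (1986), 96--135.

\bibitem[FJ1]{FJ1} F. T. Farrell and L. E. Jones, \emph{A topological analogue of
Mostow's rigidity theorem}, J. Amer. Math. Soc. \textbf{2} (1989), 257--370.

\bibitem[FJ2]{FJ2} F. T. Farrell and L. E. Jones, \emph{Negatively curved manifolds with
exotic smooth structures}, J. Amer. Math. Soc. \textbf{2} (1989), 899--908.

\bibitem[FJO]{FJO} F. T. Farrell, L. E. Jones and P. Ontaneda, \emph{Hyperbolic manifolds
with negatively curved exotic triangulations in dimensions greater than five},
J. Differential Geom. \textbf{48} (1998), 319--322.

\bibitem[G1]{G1} W. Goldman, \emph{Conformally flat manifolds with nilpotent holonomy and
the uniformization problem for $3$-manifolds}, Trans. Amer. Math. Soc. \textbf{278}
(1983), 573--583.

\bibitem[G2]{G2} W. Goldman, \emph{Projective structures with Fuchsian holonomy},
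J. Differential Geom. \textbf{25} (1987), 297--326.

\bibitem[HJ]{HJ} X. H. Han and R. Jiang, \emph{Asymptotically geodesic hypersurfaces and
the fundamental groups of hyperbolic manifolds}, arXiv:2603.24869.

\bibitem[JM]{JM} D. Johnson and J. Millson, \emph{Deformation spaces associated to compact
hyperbolic manifolds}, Discrete Groups in Geometry and Analysis, Birkh\"auser, 1987,
48--106.

\bibitem[K]{K} M. Kapovich, \emph{Conformally flat metrics on $4$-manifolds},
J. Differential Geom. \textbf{66} (2004), 289--301.

\bibitem[KM]{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres. I}, Ann. of
Math. \textbf{77} (1963), 504--537.

\bibitem[KS]{KS} R. Kirby and L. Siebenmann, \emph{Foundational essays on topological
manifolds, smoothings, and triangulations}, Ann. of Math. Studies \textbf{88}, Princeton
Univ. Press, 1977.

\bibitem[Ku]{Ku} N. Kuiper, \emph{On conformally-flat spaces in the large}, Ann. of Math.
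\textbf{50} (1949), 916--924.

\bibitem[Mi]{Mi} J. Millson, \emph{On the first Betti number of a constant negatively
curved manifold}, Ann. of Math. \textbf{104} (1976), 235--247.

\bibitem[Mo]{Mo} G. D. Mostow, \emph{Quasi-conformal mappings in $n$-space and the
rigidity of hyperbolic space forms}, Publ. Math. IH\'ES \textbf{34} (1968), 53--104.

\bibitem[O]{O} P. Ontaneda, \emph{Hyperbolic manifolds with negatively curved exotic
triangulations in dimension six}, J. Differential Geom. \textbf{40} (1994), 7--22.

\bibitem[R]{R} L. Ruffoni, \emph{Manifolds without real projective or flat conformal
structures}, arXiv:2206.07206.

\bibitem[Sc]{Sc} P. Scott, \emph{Subgroups of surface groups are almost geometric},
J. London Math. Soc. \textbf{17} (1978), 555--565.

\bibitem[Su]{Su} D. Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, Geometric
Topology (Athens, Georgia, 1977), Academic Press, 1979, 543--555.

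\end{thebibliography}

\end{document}
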